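\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm e}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[One-point rigidity for expanding maps]{Differentiability at one point and rigidity of conjugacies between expanding maps in higher dimensions}
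\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a topological conjugacy between two smooth expanding maps of the $n$-torus with irreducible linear part is a $C^\infty$ diffeomorphism as soon as it has an invertible derivative at a single point. No conformality, domination or closeness to a linear map is assumed. For every reducible linear part there are counterexamples. On an arbitrary closed manifold the same rigidity holds for an open and dense set of expanding maps. Consequently, in both situations a conjugacy is either smooth, or else it fails to be differentiable on a set of positive Hausdorff dimension.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

How much differentiability can a conjugacy between two expanding maps have without being smooth? In this paper we consider this question in arbitrary dimension. Throughout, \emph{smooth} means $C^\infty$, and $M$, $M'$ are closed connected manifolds of dimension $n\geq1$. A smooth self-map is \emph{expanding} if its derivative stretches every non-zero tangent vector, for some Riemannian metric. Let $S:M\to M$ and $T:M'\to M'$ be expanding, and let $\Theta:M\to M'$ be a homeomorphism with
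\[
T\circ\Theta=\Theta\circ S .
\]
Such a conjugacy exists whenever $S$ and $T$ are homotopic \cite{Shub}, and it is H\"older continuous together with its inverse. The manifold $M$ is the disjoint union of the three sets
\begin{align*}
\cD&:=\{x\in M: D_x\Theta\text{ exists and is invertible}\},\\
\cD_0&:=\{x\in M: D_x\Theta\text{ exists and is not invertible}\},\\
\cD_\sim&:=\{x\in M: \Theta\text{ is not differentiable at }x\}.
\end{align*}
Here differentiability is meant pointwise, and nothing is required at neighbouring points. Our first main result holds for all expanding maps.

\begin{thm}\label{thm:general}
Suppose that $\cD\neq\emptyset$. Then $S$ and $T$ preserve smooth foliations of the same codimension $r\geq1$, such that $\Theta$ maps leaves to leaves and induces smooth diffeomorphisms between local transversals. In particular, if $S$ preserves no smooth foliation of dimension strictly between $0$ and $n$, then $\Theta$ is a smooth diffeomorphism.
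\end{thm}

An expanding map of the torus $\T^n=\R^n/\Z^n$ is homotopic to an expanding integer matrix $L$, its \emph{linear part}. We call $L$ \emph{irreducible} if its characteristic polynomial is irreducible over $\Q$. Maps with irreducible linear part can well preserve smooth foliations, and the conjugacy can be smooth across these without being smooth (see Example 1 in Section \ref{sec:examples}). Our second and principal result shows that one point nevertheless always suffices.

\begin{thm}\label{thm:main}
Let $S$ and $T$ be smooth expanding maps of $\T^n$, and let the linear part of $S$ be irreducible. If $\Theta$ has an invertible derivative at one point, then $\Theta$ is a smooth diffeomorphism.
\end{thm}

For $n=1$ this statement goes back to Sullivan \cite{Sullivan} (see also Cui \cite{Cui}), and it complements the theorem of Shub and Sullivan \cite{SS} on absolutely continuous conjugacies. It is a dynamical counterpart of Tukia's theorem \cite{Tukia} for M\"obius groups. It has been extended to basic sets on surfaces by Ferreira and Pinto \cite{FP}, and to interval maps with critical points by Jiang \cite{Jiang} and by Alves, Pinheiro and Pinto \cite{APP}. Jordan, Kesseb\"ohmer, Pollicott and Stratmann \cite{JKPS} showed for expanding interval maps that either the conjugacy is a diffeomorphism, or $\cD$ is empty and the points of non-differentiability form a set of positive Hausdorff dimension, which they computed. In all these works the expansion is one-dimensional or conformal. A ball of radius $t$ about the given point can therefore be enlarged by the dynamics to a set comparable with a ball, and the error $o(t)$ in the definition of the derivative remains negligible. For a non-conformal map this error is magnified exponentially, and the argument breaks down.

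The non-conformal results known to us start from global information. Gogolev and Rodriguez Hertz \cite{GRH} obtain smoothness of $\Theta$ from equality of the Jacobians at all periodic orbits, for an open and dense set of expanding maps, and also for irreducible toral maps whose measure of maximal entropy is singular. For Anosov diffeomorphisms, Kalinin, Sadovskaya and Wang \cite{KSW} show that a $C^1$ conjugacy to an irreducible linear automorphism is smooth, and that near the linear map a Lipschitz conjugacy is enough. In Theorem \ref{thm:main} both maps may be non-linear, they are arbitrary within their homotopy class, and the hypothesis concerns one point. We obtain the following higher dimensional form of the rigidity dichotomy of \cite{JKPS}.

\begin{cor}\label{cor:dichotomy}
Assume that $S$ and $T$ are as in Theorem \ref{thm:main}, or that $S$ preserves no smooth foliation of dimension strictly between $0$ and $n$. Let $\alpha>0$ be a H\"older exponent of $\Theta$. Then exactly one of the following holds.
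\begin{enumerate}
\item $\Theta$ is a smooth diffeomorphism.
\item $\cD=\emptyset$, the set $\Theta(\cD_\sim)$ has full volume, and $\dim_H(\cD_\sim)\geq\alpha n$.
\end{enumerate}
In particular, $\Theta$ is a smooth diffeomorphism if it is Lipschitz, or if $\dim_H(\cD_\sim)=0$.
\end{cor}

The next two results show that Theorem \ref{thm:general} gives rigidity for most maps, and that the hypothesis on $L$ in Theorem \ref{thm:main} is exactly the right one.

\begin{prop}\label{prop:generic}
In the space of smooth expanding maps of $M$ with the $C^\infty$ topology, there is an open and dense set of maps which preserve no smooth subbundle of rank strictly between $0$ and $n$.
\end{prop}

\begin{prop}\label{prop:sharp}
For every reducible expanding integer matrix $L$ there are smooth expanding maps $S$, $T$ of $\T^n$ with linear part $L$, and a conjugacy $\Theta$ between them, such that $\cD\neq\emptyset$ and $\Theta$ is not $C^1$.
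\end{prop}

We prove Theorem \ref{thm:general} in Section \ref{sec:general}, and Theorem \ref{thm:main} together with its corollary in Section \ref{sec:main}. Section \ref{sec:examples} contains two examples, the second of which is a bi-Lipschitz conjugacy between analytic expanding maps which is not $C^1$. The two propositions are proved in Section \ref{sec:props}.

\begin{rem}
(1) The plan of the proofs is as follows. Rescaling at a point of $\cD$ along suitable times produces one non-constant smooth function on $M$ which remains smooth when transported by $\Theta$. This gives Theorem \ref{thm:general}. For Theorem \ref{thm:main} we repeat the rescaling inside the foliation along which the linearising coordinates of $S$ and $T$ are not yet known to be smooth. This gives information on a single leaf only, which we spread to all leaves by Diophantine approximation. A transfer operator acting on quadratic forms then yields one more smooth linearising coordinate, which is a contradiction.

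(2) Matching functions, and the argument which shows that their differentials have constant rank, are taken from \cite[Section 4.1]{GRH}. Diophantine properties of invariant linear foliations were used to gain regularity in \cite{Gogolev} and \cite{KSW}. The choice of times in Proposition \ref{prop:zoom} is of the kind introduced by Pliss \cite{Pliss}, and Lemma \ref{lem:screw} rests on the description of screw lines by von Neumann and Schoenberg \cite{vNS}. The skew products in Sections \ref{sec:examples} and \ref{sec:props} are modelled on those of de la Llave \cite{Llave}.

(3) Our proofs use Taylor expansions of high order, and hence do not cover the $C^{1+\epsilon}$ maps of \cite{JKPS}. We also do not determine the exact value of $\dim_H(\cD_\sim)$.
\end{rem}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

\subsection{Matching functions}

We lift $S$, $T$ and $\Theta$ to the universal covers so that $T\circ\Theta=\Theta\circ S$ still holds, and we keep the same names for the lifts. The lifts of $S$ and $T$ are diffeomorphisms, with inverses $F$ and $G$. There are constants $0<\kappa<\theta<1$ such that $DF$ and $DG$ multiply the length of each vector by a factor between $\kappa$ and $\theta$. We write $a\ll b$ if $a\leq Cb$ for a constant $C$. By the chain rule and induction, the derivatives of $F^k$ and $G^k$ of any fixed positive order are $\ll\theta^k$.

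Let $\Gamma$ be the group of diffeomorphisms of $\tilde M$ generated by $S$ and the deck transformations. Via $\Theta$ it also acts smoothly on $\tilde M'$. An orbit of the deck group is $R$-dense for some $R$, so its image under $F^k$ is $\theta^kR$-dense. Hence every $\Gamma$-orbit is dense, and we have the following principle.
\begin{equation}\label{eq:rank}
\parbox{0.85\textwidth}{\emph{A bounded, $\Gamma$-invariant, lower semicontinuous function with integer values is constant.}}
\end{equation}
Indeed, the set on which it is maximal is open and invariant.

Let $\cW$ be a smooth foliation. We write $d_\cW$ for the differential along its leaves. A function on an open set is of \emph{class $\cC(\cW)$} if it is locally H\"older continuous, it is smooth along the leaves, and each of its leafwise derivatives is locally bounded. By interpolation, these derivatives are then of class $\cC(\cW)$ as well. For the foliation $\cW_0$ with only one leaf, this is the class of smooth functions.

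\begin{defn*}
A smooth $\Gamma$-invariant foliation $\cW$ of $\tilde M$ of positive dimension is \emph{admissible} if its image under $\Theta$, which we also denote by $\cW$, is a smooth foliation. A \emph{matching pair} for $\cW$ consists of functions $u$ and $v$ of class $\cC(\cW)$, defined on an open set and on its image under $\Theta$, such that $u=v\circ\Theta$. We then call $u$ a \emph{matching function}, and we put
\[
\cA(\cW)_x:=\{d_\cW u(x): u\text{ is a matching function defined near }x\}.
\]
\end{defn*}

\begin{lem}\label{lem:matching}
$\cA(\cW)$ is a $\Gamma$-invariant subbundle of $T^*\cW$ of class $\cC(\cW)$. If $r$ is its rank, then near each point there is an $\R^r$-valued matching pair $(u,v)$ such that both $u$ and $v$ are submersions on the leaves.
\end{lem}

\begin{proof}
The dimension of $\cA(\cW)_x$ is invariant and lower semicontinuous, so it is a constant $r$. This gives the first assertion. Let $r'$ be the corresponding rank on $\tilde M'$. Near $x$ choose matching pairs $(u,v)$ and $(u',v')$ such that $u$ is a leafwise submersion to $\R^r$ and $v'$ is a leafwise submersion to $\R^{r'}$. On the local leaves through $x$ and $\Theta(x)$ we have $u'=\phi\circ u$ and $v=\psi\circ v'$, with $\phi$ and $\psi$ smooth. Therefore $u=\psi\circ\phi\circ u$ and $v'=\phi\circ\psi\circ v'$. Since submersions are open, $\phi$ and $\psi$ are mutually inverse. Thus $r=r'$, and $v$ is a leafwise submersion near $\Theta(x)$.
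\end{proof}

The level sets of the maps $u$ in Lemma \ref{lem:matching} inside the leaves of $\cW$ fit together to a $\Gamma$-invariant foliation $\cE(\cW)$ of dimension $\dim\cW-r$. Its leaves are smooth, although it need not be smooth transversally. A path in a leaf of $\cW$ runs in a leaf of $\cE(\cW)$ precisely if all matching functions are locally constant along it. If $r=\dim\cW$, then $\Theta$ is a smooth diffeomorphism on each leaf, and its leafwise derivative $D_\cW\Theta$ is H\"older continuous.

\subsection{The geometry of $\Theta$ near a point of differentiability}

\begin{prop}\label{prop:zoom}
Let $\cW$ be admissible and let $\cD\neq\emptyset$. Then there are a non-empty open subset $O$ of some leaf of $\cW$, and smooth functions $u$ on $O$ and $v$ on $\Theta(O)$, such that $u=v\circ\Theta$ and $d_\cW u$ vanishes nowhere on $O$.
\end{prop}

\begin{proof}
Let $x_0$ be a lift of a point of $\cD$, and put $x_k:=S^k(x_0)$. Use charts in which $x_0$ and $\Theta(x_0)$ are the origin of $\R^n$. Let $B_k$ and $B_k'$ be the closed balls in the leaves through $x_k$ and $\Theta(x_k)$, centred at these points, with small radii independent of $k$ and such that $\Theta(B_k)\subset B_k'$. Consider the $\R^n$-valued maps
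\[
u_k:=F^k|_{B_k},\qquad v_k:=G^k|_{B'_k},\qquad\text{and put}\quad a_k:=\sup|u_k|.
\]
We have $\kappa^k\ll a_k\ll\theta^k$. Differentiability at $x_0$ gives, uniformly on $B_k$,
\begin{equation}\label{eq:zoom}
v_k\circ\Theta=\Theta\circ u_k=D_{x_0}\Theta\cdot u_k+o(a_k).
\end{equation}
By uniform continuity of $\Theta^{-1}$, there is $j_0$ with $G^{j_0}(B_k')\subset\Theta(B_{k-j_0})$ for all $k\geq j_0$. Hence $\sup|v_k|\ll a_{k-j_0}$.

Since $a_k(2/\kappa)^k\to\infty$, there are infinitely many $k$ such that
\begin{equation}\label{eq:record}
a_j\leq(2/\kappa)^{k-j}a_k\quad\text{for all }0\leq j\leq k.
\end{equation}
We claim that along these $k$ the maps $u_k/a_k$ and $v_k/a_k$ are bounded in the $C^m$ norm $\|\cdot\|_m$, for each $m$. We may assume that $\theta^m<\kappa/4$. As $u_k=u_{k-N}\circ F^N$, the chain rule gives
\[
\|u_k\|_m\leq C_m\theta^{mN}\|u_{k-N}\|_m+C_{m,N}\|u_{k-N}\|_{m-1},
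\]
where $C_m$ does not depend on $N$. Fix $N$ large, and use the interpolation inequality $\|\cdot\|_{m-1}\leq\eta\|\cdot\|_m+C_\eta\|\cdot\|_0$ with $\eta$ small. It follows that
\[
\|u_k\|_m\leq(\kappa/4)^N\|u_{k-N}\|_m+Ca_{k-N}\quad\text{for all }k\geq N.
\]
Iterating, we find for $k$ as in \eqref{eq:record} that
\[
\|u_k\|_m\ll(\kappa/4)^k+\sum_{1\leq j\leq k/N}(\kappa/4)^{jN}a_{k-jN}\ll a_k.
\]
The same computation, with $\sup|v_j|\ll a_{j-j_0}$, gives $\|v_k\|_m\ll a_k$. This proves the claim.

After applying deck transformations and passing to a subsequence, the points $x_k$ converge, and $u_k/a_k$ and $v_k/a_k$ converge in $C^\infty$ to maps $u_\infty$ and $v_\infty$ on the limit balls. The map $u_\infty$ vanishes at the centre and has supremum $1$. By \eqref{eq:zoom} we have $v_\infty\circ\Theta=D_{x_0}\Theta\cdot u_\infty$. As $D_{x_0}\Theta$ is invertible, some component $u$ of the right hand side is not constant. Let $v$ be the same component of $v_\infty$, and let $O$ be the set of interior points at which $d_\cW u\neq0$.
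\end{proof}

For $\cW=\cW_0$ the set $O$ is open in $\tilde M$, and so $\cA(\cW_0)$ has rank $r\geq1$. By Lemma \ref{lem:matching}, the foliation $\cE(\cW_0)$ and its image under $\Theta$ are given locally by smooth submersions $u$ and $v$ to $\R^r$ with $u=v\circ\Theta$. They are $\Gamma$-invariant, and thus descend to invariant foliations of $M$ and $M'$. If $r=n$, then locally $\Theta=v^{-1}\circ u$ is a smooth diffeomorphism. This proves Theorem \ref{thm:general}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The linear model}

Conjugating $T$ by a toral automorphism, we may assume that $\Theta$ is homotopic to the identity. By \cite{Shub} there are H\"older homeomorphisms $H_S$ and $H_T$ of $\R^n$, commuting with the translations $\tau_z$ by $z\in\Z^n$, such that
\[
H_S\circ S=L\circ H_S,\qquad H_T\circ T=L\circ H_T,\qquad H_S=H_T\circ\Theta.
\]
We refer to them as \emph{linear coordinates}. In these coordinates $\Gamma$ is generated by $L$ and $\Z^n$, and so it contains the dense group of translations $\Lambda:=\bigcup_kL^{-k}\Z^n$. Since $L$ is irreducible, its eigenvalues are distinct. By an \emph{invariant subspace} we mean an $L$-invariant subspace $W$ of $\R^n$, and $\pi:\R^n\to\R^n/W$ denotes the projection. The following lemma is standard.

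\begin{lem}\label{lem:dioph}
Let $W\neq0$ be an invariant subspace.
\begin{enumerate}
\item Each non-zero integer linear functional $\xi$ satisfies $\|\xi|_W\|\gg|\xi|^{1-n}$.
\item For $0<\epsilon<1$, the ball of radius $C\epsilon^{-2n}$ in $W$ is $\epsilon$-dense modulo $\Z^n$.
\end{enumerate}
\end{lem}

\begin{proof}
The complexification of $W$ contains an eigenvector $e$, with eigenvalue $\lambda$ say, whose entries are algebraic integers in $\Q(\lambda)$. Its Galois conjugates form a basis of $\mathbb C^n$. Hence the norm of the algebraic integer $\xi(e)$ is a non-zero integer, and $|\xi(e)|\gg|\xi|^{1-n}$. For (2), take a smooth function on $\T^n$ with integral $1$, supported in a given $\epsilon$-ball, whose Fourier coefficients are $\ll(\epsilon|\xi|)^{-2n}$. Its average over $\{s\operatorname{Re}e+t\operatorname{Im}e:0\leq s,t\leq R\}$ differs from $1$ by $\ll\sum_{\xi\neq0}(\epsilon|\xi|)^{-2n}R^{-1}|\xi|^{n-1}\ll R^{-1}\epsilon^{-2n}$. So it is non-zero for $R=C\epsilon^{-2n}$.
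\end{proof}

The linear functionals $\ell$ for which $\ell H_S:=\ell\circ H_S$ is smooth form a vector space, which is invariant under $\ell\mapsto\ell L$. Let $W_S$ be their common kernel. This is an invariant subspace, and
\begin{equation}\label{eq:WS}
\ell H_S\text{ is smooth}\iff\ell|_{W_S}=0.
\end{equation}
Define $W_T$ in the same way. If $W\supset W_S$ is invariant, then $\pi H_S$ is smooth and surjective. Its rank is constant by \eqref{eq:rank}, so it is a submersion by Sard's theorem. Its fibres form a smooth $\Gamma$-invariant foliation, which we also denote by $W$. If $W\neq0$ contains $W_S+W_T$, this foliation is admissible. The space $W=\R^n$ corresponds to $\cW_0$.

\begin{lem}\label{lem:chart}
Let $W\supset W_S$ be invariant. There are $d\in\N$ and a smooth diffeomorphism $(b,y):\R^n\to(\R^n/W)\times\R^{\dim W}$, with $b=\pi H_S$, which sends the fixed point of $F$ to the origin and in which all $F^k$, $k\geq0$, are polynomial maps of degree at most $d$.
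\end{lem}

\begin{proof}
By Sternberg's theorem \cite{Sternberg}, near its fixed point the smooth contraction $F$ is smoothly conjugate to a polynomial map containing only resonant monomials. The conjugacy extends by equivariance to a global chart $(\xi_1,\dots,\xi_n)$. Choose the coordinates adapted to the generalised eigenspaces of the derivative, and give $\xi_i$ the weight $\chi_i>0$, where $\e^{-\chi_i}$ is the modulus of the corresponding eigenvalue. Then the $i$-th component of $F$ is weighted homogeneous of weight $\chi_i$. The polynomial maps with this property and with invertible linear part form a group, whose elements have degree at most $\max\chi_i/\min\chi_i$.

Let $\ell$ be a complex functional with $\ell|_W=0$ and $\ell L=\lambda\ell$. The smooth function $P=\ell H_S$ satisfies $P\circ F=\lambda^{-1}P$. On polynomials of weight $s$, composition with $F$ has only eigenvalues of modulus $\e^{-s}$. So the Taylor series of $P$ is a polynomial of weight $\log|\lambda|$. The remainder is flat and satisfies the same equation, and iterating this equation shows that it vanishes. Taking real and imaginary parts, we see that in a suitable basis the components of $b$ are weighted homogeneous polynomials. Their differentials at the origin are independent. Completing them by some of the $\xi_i$ gives, up to reordering, an element of the above group, and this is the required chart.
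\end{proof}

\begin{lem}\label{lem:dense}
Let $W\supset W_S+W_T$ be invariant and non-zero. If $\cE(W)$ has positive dimension, then each of its leaves is dense modulo $\Z^n$.
\end{lem}

\begin{proof}
We work in linear coordinates. Consider the paths in $W$ which start at $0$ and all of whose translates run in leaves of $\cE(W)$. Their endpoints form a connected $L$-invariant subgroup $E$ of $W$. Take any non-constant path in a leaf of $\cE(W)$. All matching functions are locally constant along its translates by $\Lambda$, and hence, by continuity, along all of its translates. Thus $E\neq0$, and the closure of $E$ is a non-zero invariant subspace. This is dense modulo $\Z^n$ by Lemma \ref{lem:dioph}, and each leaf contains a coset of $E$.
\end{proof}

\subsection{From one leaf to all leaves}

\begin{prop}\label{prop:spread}
Let $W\supset W_S+W_T$ be invariant and non-zero, and let $\cD\neq\emptyset$. Then $\cA(W)\neq0$.
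\end{prop}

\begin{proof}
Use the charts of Lemma \ref{lem:chart} for $S$ and for $T$, with a common bound $d$. In these we have $\Theta(b,y)=(b,\Theta_b(y))$. Let $B$ be the closed unit ball in $\R^{\dim W}$. We claim that there is $d'$ such that for every $b$ there are polynomials $p$, $q$ of degree at most $d'$ with
\begin{equation}\label{eq:pq}
p\neq0,\qquad p(0)=0,\qquad p=q\circ\Theta_b\ \text{ on }B.
\end{equation}

Take $O$, $u$, $v$ from Proposition \ref{prop:zoom}. Shrinking $O$, we may assume that $u$ and $v$ are restrictions of smooth compactly supported functions on $\R^n$, and that $|d_Wu|\gg1$ on $O$. Fix $\zeta\in H_S(O)$, and fix $\xi\in\R^n$ with $\pi\xi=b$. For $J\in\N$ put $\epsilon_J:=\|L\|^{-J}/J$ and $k:=C_0J$, where the integer $C_0$ is so large that $\|L^{-k}\|\epsilon_J^{-2n}\to0$ as $J\to\infty$. By Lemma \ref{lem:dioph} there are $w\in W$, $z\in\Z^n$ and $e\in\R^n$, depending on $J$, with
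\[
L^k\zeta+w=L^{-J}\xi+z+e,\qquad|w|\ll\epsilon_J^{-2n},\qquad|e|\leq\epsilon_J.
\]
Put $\xi_J:=\xi+L^Je$, $b_J:=\pi\xi_J$ and $\gamma_J:=F^k\circ\tau_z\circ F^J\in\Gamma$. Then $b_J\to b$, and in linear coordinates
\[
\gamma_J(\xi_J+w')=\zeta+L^{-k}w+L^{-k-J}w'\quad\text{for }w'\in W.
\]
Hence $\gamma_J(\{b_J\}\times B)\subset O$ for large $J$. It follows that $u\circ\gamma_J=v\circ\gamma_J\circ\Theta$ on $\{b_J\}\times B$, and that the oscillation $\sigma_J$ of $u\circ\gamma_J$ on this set satisfies $\sigma_J\gg\kappa^{k+J}$.

Choose $K$ with $\theta^K<\kappa^{C_0+1}$. The functions $u\circ F^k\circ\tau_z$ are bounded in $C^K$, uniformly in $k$ and $z$. Replace them by their Taylor polynomials of degree $K-1$ at the origin of the chart, and compose with $F^J$. Since $F^J$ maps $\{b_J\}\times B$ into a ball of radius $\ll\theta^J$ about the origin, we obtain polynomials $p_J$ of degree at most $d':=dK$ with
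\[
u\circ\gamma_J(b_J,\cdot)=p_J+O(\theta^{KJ})=p_J+o(\sigma_J)\quad\text{on }B.
\]
In the same way, $v\circ\gamma_J(b_J,\cdot)=q_J+o(\sigma_J)$ on $\Theta_{b_J}(B)$ with $\deg q_J\leq d'$. The polynomials $(p_J-p_J(0))/\sigma_J$ have oscillation $1+o(1)$ on $B$. The polynomials $(q_J-p_J(0))/\sigma_J$ are uniformly bounded on the sets $\Theta_{b_J}(B)$, and for large $J$ these sets contain a fixed ball. A limit along a subsequence therefore satisfies \eqref{eq:pq}. As $d'$ does not depend on $b$, the claim is proved.

On the finite dimensional space of pairs $(p,q)$ of degree at most $d'$, consider the quadratic form $p(0)^2+\int_B(p-q\circ\Theta_b)^2$. Its coefficients are locally H\"older in $b$, and its kernel is non-trivial for each $b$. On the open set where its rank is maximal, the kernel has a local H\"older section $(p_b,q_b)\neq0$. The polynomial $p_b$ is not constant, since $p_b=0$ would force $q_b$ to vanish on an open set. Thus $(b,y)\mapsto p_b(y)$ and $(b,y)\mapsto q_b(y)$ form a matching pair whose leafwise differential is not identically zero.
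\end{proof}

\subsection{A transfer operator on quadratic forms}

Let $\cV\neq0$ be a H\"older vector bundle over $\T^n$, with H\"older isomorphisms $A_x:\cV_x\to\cV_{Sx}$. Equivalently, $\cV$ is a bundle over $\R^n$ on which $\Gamma$ acts. On continuous sections $Q$ of the symmetric square of $\cV$ over $\T^n$ we define
\[
(\cL Q)(x):=\sum_{Sy=x}A_yQ(y),\qquad(S^*Q)(x):=A_x^{-1}Q(Sx),
\]
so that $\cL S^*=(\deg S)\id$. The operator $\cL$ preserves positive semidefinite sections. Let $\rho>0$ be its spectral radius for the supremum norm. If $I$ is a fixed positive definite H\"older section, then $\|\cL^k\|$, $\|\cL^kI\|_0$ and $\sup_x\sum_{S^ky=x}\|A^k_y\|^2$ are comparable, uniformly in $k$. Here $A^k_y:=A_{S^{k-1}y}\cdots A_y$.

Let $\cE$ be one of the foliations $W$ or $\cE(W)$, of positive dimension. By Lemmas \ref{lem:dioph} and \ref{lem:dense}, its leaves are dense in $\T^n$. We call $\cV$ \emph{flat along $\cE$} if it carries a $\Gamma$-invariant family of local H\"older frames, any two of which differ by a matrix which is locally constant along $\cE$. A section is \emph{parallel} if its coefficients in these frames are locally constant along $\cE$.

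\begin{lem}\label{lem:PF}
\begin{enumerate}
\item There is a non-zero H\"older section $Q\geq0$ with $\cL Q=\rho Q$.
\item If such a $Q$ lies in a finite dimensional $S^*$-invariant space of sections, then $Q$ has constant rank and $S^*Q=cQ$, where $c:=\deg S/\rho$.
\item If $\cV$ is flat along $\cE$, then $Q$ can be chosen parallel, and then (2) applies.
\item Let $W\supset W_S$ be invariant. If $\cV$ and $A$ are of class $\cC(W)$, then so is every H\"older solution of $\cL Q=\rho Q$. In particular, if $\cV$ and $A$ are smooth, then so is $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $\cV$ in a trivial bundle and extend $A$ by zero on the orthogonal complement. Sections then become symmetric matrix functions, on which $\cL$ acts by $Q(y)\mapsto A_yQ(y)A_y^{\mathsf T}$ and summation.

(1) For $t>\rho$ put $Q_t:=\sum_{k\geq0}t^{-k}\cL^kI$. If $Q_t\leq CI$, then $\cL Q_t=t(Q_t-I)\leq t(1-1/C)Q_t$, and hence $\rho\leq t(1-1/C)$. Therefore $\|Q_t\|_0\to\infty$ as $t\searrow\rho$. For a small exponent $\alpha$, the H\"older seminorm satisfies
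\[
[\cL^NQ]_\alpha\leq C\theta^{\alpha N}\|\cL^N\|\,[Q]_\alpha+C_N\|Q\|_0 ,
\]
and we fix $N$ with $C\theta^{\alpha N}\|\cL^N\|<\rho^N/2$. This shows that the series for $Q_t$ converges in the H\"older norm. Since $Q_t=\sum_{k<N}t^{-k}\cL^kI+t^{-N}\cL^NQ_t$, it also shows that $[Q_t]_\alpha\ll\|Q_t\|_0$. Any uniform limit point $Q$ of $Q_t/\|Q_t\|_0$, as $t\searrow\rho$, has the required properties.

(2) The injective map $S^*$ is bijective on the given space, so $Q=S^*Q'$ for some $Q'$. Applying $\cL$ gives $\rho Q=(\deg S)Q'$, and hence $S^*Q=cQ$. The rank is constant by \eqref{eq:rank}.

(3) Let $x$ and $x'$ be joined by a short path in a leaf of $\cE$, and let $\Pi$ denote parallel transport along this path, or along its image under an inverse branch $\phi$ of $S^k$. The image has length $\ll\theta^k$, so $\Pi I(\phi x)$ lies between $(1\pm C\theta^{\alpha k})I(\phi x')$. Applying $A^k$ and summing over $\phi$, we see that $\Pi\,\cL^kI(x)$ lies between $(1\pm C\theta^{\alpha k})\cL^kI(x')$. Any finite number of terms is negligible in $Q_t/\|Q_t\|_0$, and thus the section $Q$ constructed in (1) is parallel. A continuous parallel section which vanishes at one point vanishes on a dense leaf. Hence these sections form a finite dimensional space, which is clearly $S^*$-invariant.

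(4) Let $\|\cdot\|_m$ be the $C^m$ norm along the leaves of $W$. The chain rule and Leibniz' rule give, for matrix functions $X$,
\[
\|\cL^NX\|_m\leq C_m\theta^{mN}\|\cL^N\|\,\|X\|_m+C_{m,N}\|X\|_{m-1}.
\]
Let $\delta>0$. Taking $N$ large, interpolating and iterating, we obtain for $k\in N\N$
\[
\|\rho^{-k}\cL^kX\|_m\ll\e^{\delta k}\bigl(\theta^{mk}\|X\|_m+\|X\|_0\bigr).
\]
Let $Q$ be $\alpha$-H\"older, let $X_k$ be a mollification of $Q$ at scale $\theta^k$, and put $Y_k:=\rho^{-k}\cL^kX_k$. Then $\|Y_k\|_m\ll\e^{\delta k}$ and $\|Y_k-Q\|_0\ll\e^{\delta k}\theta^{\alpha k}$. By interpolation, $\|Y_{k+N}-Y_k\|_{m-1}\ll\e^{\delta k}\theta^{\alpha k/m}$, which is summable for small $\delta$. So $\|Q\|_{m-1}<\infty$ for every $m$. The last assertion is the case $W=\R^n$.
\end{proof}

The next lemma allows us to recognise linear coordinates.

\begin{lem}\label{lem:screw}
Let $W\supset W_S$ be invariant. Suppose that on each leaf of $W$ we are given a map $U$ to $\R^s$, such that $\Delta(x,x'):=|U(x)-U(x')|^2$ is a continuous, $\Z^n$-invariant, non-zero function on the set of pairs of points lying in a common leaf. Suppose also that $\Delta(Sx,Sx')=c\Delta(x,x')$. Then there is a non-zero quadratic form $q\geq0$ on $W$ with $q\circ L=cq$ and $\Delta(x,x')=q(H_Sx-H_Sx')$. On each leaf, $U$ is an affine function of $H_S$.
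\end{lem}

\begin{proof}
In linear coordinates $\Delta$ is invariant under $\Lambda$, and hence under all translations. So $\Delta(x,x')=q(H_Sx-H_Sx')$ for a continuous function $q$ on $W$ with $q\circ L=cq$. As $L^{-k}\to0$ and $q(0)=0$, we have $c>1$.

Identify one leaf with $W$, assume that $U(0)=0$, and let $V$ be the span of the image of $U$. The translations of $W$ induce a continuous action of $W$ on $V$ by affine isometries. Let $V_0$ be the space of vectors fixed by all their linear parts. On $V_0$ the action is by translations which depend linearly on $w\in W$. On $V_0^\perp$ the linear part of a generic element does not have the eigenvalue $1$. This element has a unique fixed point, which by commutativity is fixed by all of $W$, and so the orbits in $V_0^\perp$ are bounded. Therefore $q=|U|^2=q_0+O(1)$ for a quadratic form $q_0$. It follows that $q=\lim_kc^{-k}q_0\circ L^k$ is itself a quadratic form. By polarisation, $\langle U(w),U(w')\rangle$ is bilinear, and hence $U$ is linear.
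\end{proof}

We will also use twice the following consequence of Leibniz' rule.
\begin{equation}\label{eq:products}
\parbox{0.85\textwidth}{\emph{If $O_1,O_2,\dots$ are functions with values in the orthogonal group, and the derivatives of $O_j$ of each positive order are $\ll\vartheta^j$ for some $\vartheta<1$, then the derivatives of $O_k\cdots O_1$ of each order are bounded uniformly in $k$.}}
\end{equation}

\subsection{Smoothness along the leaves implies smoothness}

This subsection concerns only the map $S$, and it applies equally to $T$.

\begin{prop}\label{prop:leafwise}
Let $\cZ$ be a space of linear functionals which is invariant under $\ell\mapsto\ell L$. If $\ell H_S$ is of class $\cC(W_S)$ for each $\ell\in\cZ$, then each $\ell\in\cZ$ vanishes on $W_S$.
\end{prop}

\begin{proof}
Suppose not. We put $W:=W_S\neq0$ and use the chart of Lemma \ref{lem:chart}. We will find a functional $\ell_1$ with $\ell_1|_W\neq0$ for which $\ell_1H_S$ is smooth, contradicting \eqref{eq:WS}.

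\emph{Polynomials}: Choose $K$ with $\theta^K\|L\|<1$. For $\ell\in\cZ$ we have $\ell H_S=(\ell L^k)H_S\circ F^k$. Near the origin, the leafwise derivatives of $(\ell L^k)H_S$ of order $K$ are $\ll\|L\|^k$. Expand this function in $y$ at $y=0$, and compose with $F^k$. We see that on each leaf $\ell H_S$ is a locally uniform limit of polynomials in $y$ of degree at most $d':=dK$. So it is such a polynomial itself.

For $b\in\R^n/W$, let $\cV_b$ be the space of functions $u$ on the leaf $b$, modulo constants, such that $u\circ\gamma$ is a polynomial in $y$ of degree at most $d'$ for every $\gamma\in\Gamma$. It contains the restrictions of all $\ell H_S$ with $\ell\in\cZ$, and is therefore non-zero. Within the space of polynomials of degree at most $d'$, it is the common kernel of a family of linear functionals which depend smoothly on $b$, namely the derivatives of order $d'+1$ of $u\circ\gamma$ at the various points $y$. Its codimension is thus lower semicontinuous, and so it is constant by \eqref{eq:rank}. Hence $\cV$ is a smooth bundle over $\R^n/W$, on which $\Gamma$ acts smoothly by composition.

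\emph{Linear coordinates}: The pull-back of $\cV$ to $\R^n$ is flat along $W$. By Lemma \ref{lem:PF} there is a smooth parallel section $Q\geq0$ of constant rank $s\geq1$ with $S^*Q=cQ$. It descends to $\R^n/W$, and we can write $Q=\sum_{i=1}^sU_i\otimes U_i$, where $U(b)=(U_1,\dots,U_s)$ is a smooth frame of the range of $Q$. Lemma \ref{lem:screw} applies to $U$. Write $q=\sum_{i=1}^s\ell_i^2$, and extend the $\ell_i$ linearly to $\R^n$. On the leaf $b$, modulo constants, we then have
\[
(\ell_1H_S,\dots,\ell_sH_S)=O(b)\,U(b),
\]
where $O(b)$ is an orthogonal matrix which depends continuously on $b$. Composition with $S$ multiplies the left hand side by $\sqrt c\,R$, with $R$ constant and orthogonal. Likewise, $U(Lb)\circ S=\sqrt c\,O'(b)^{-1}U(b)$, with $O'$ smooth and orthogonal. Hence $O(Lb)=R\,O(b)\,O'(b)$, and
\[
O(b)=R^k\,O(L^{-k}b)\,O'(L^{-k}b)\cdots O'(L^{-1}b).
\]
If we replace the factor $O(L^{-k}b)$ by $O(0)$, we obtain smooth functions which converge locally uniformly to $O$. By \eqref{eq:products} their derivatives are locally bounded, and so $O$ is smooth. For $P:=\ell_1H_S$ we conclude that $P(b,y)-P(b,0)$ is a smooth function of $(b,y)$.

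\emph{The transversal direction}: It remains to show that the continuous function $\phi(b):=P(b,0)$ is smooth, and we may assume that $W\neq\R^n$. Since $P\circ\tau_z=P+\ell_1(z)$, the function $\phi(b+\pi z)-\phi(b)$ is smooth for every $z\in\Z^n$. Choose a lattice $\Lambda'\subset\pi\Z^n$ in $\R^n/W$, and a smooth compactly supported function $\chi$ whose $\Lambda'$-translates sum to $1$. Then
\[
\bar\phi(b):=\sum_{\lambda\in\Lambda'}\chi(b+\lambda)\phi(b+\lambda)
\]
is $\Lambda'$-periodic, and $\bar\phi-\phi$ is smooth. Hence $\bar\phi(b+\pi e_j)-\bar\phi(b)$ is smooth and periodic for each standard basis vector $e_j$.

Let $\eta\neq0$ be in the lattice dual to $\Lambda'$, viewed as a functional on $\R^n$ which vanishes on $W$. Let $\xi$ be a nearest integer functional. If $\xi\neq0$, then $|\eta-\xi|\geq\|\xi|_W\|\gg|\eta|^{1-n}$ by Lemma \ref{lem:dioph}. If $\xi=0$, the same bound is trivial. Therefore $|\e^{2\pi i\eta(e_j)}-1|\gg|\eta|^{1-n}$ for some $j$. It follows that the Fourier coefficients of $\bar\phi$ decay faster than any power. So $\phi$ and $P$ are smooth.
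\end{proof}

\subsection{Conclusion of the proof}

Assume that $\cD\neq\emptyset$, and that $\Theta$ is not a smooth diffeomorphism. Put
\[
W:=W_S+W_T.
\]
Then $W\neq0$, since otherwise $H_S$ and $H_T$ would be smooth diffeomorphisms. By Proposition \ref{prop:spread}, the bundle $\cA:=\cA(W)$ has rank $r\geq1$. Let $\cL$ be its transfer operator, for the natural action of $\Gamma$ on covectors. Sections of the symmetric square of $\cA$ are quadratic forms on the leaves of $W$, and $S^*$ is the usual pull-back. We derive a contradiction in three steps.

\emph{An invariant quadratic form}: We claim that there is a non-zero section $Q\geq0$, of class $\cC(W)$ and of constant rank, with $S^*Q=cQ$ for $c=\deg S/\rho$.

If $r<\dim W$, then the frames $d_Wu$ given by Lemma \ref{lem:matching} make $\cA$ flat along $\cE(W)$. In this case the claim follows from Lemma \ref{lem:PF}.

Now let $r=\dim W$, so that $\cA=T^*W$. The H\"older bundle isomorphism $D_W\Theta$ conjugates $\cL$ to the corresponding operator for $T$. Take $Q$ from Lemma \ref{lem:PF} (1). By part (4) of that lemma, applied to $S$ and to $T$, both $Q$ and its push-forward under $D_W\Theta$ are smooth. Let us call a leafwise quadratic form on an open set \emph{matching} if it has this property. By Lemma \ref{lem:PF} (2), it is enough to show that the matching forms on $\T^n$ constitute a finite dimensional space.

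By \eqref{eq:rank}, the values at $x$ of the matching forms defined near $x$ span a space whose dimension does not depend on $x$. So every matching form is locally a combination of pointwise independent matching forms taken from a fixed frame. The coefficients are smooth, and by pushing forward we see that they remain smooth when composed with $\Theta^{-1}$. That is, they are matching functions for $\cW_0$, and hence they are locally constant along $\cE(\cW_0)$. This foliation has positive dimension, because $\Theta$ is not a smooth diffeomorphism. By Lemma \ref{lem:dense} its leaves are dense. Thus a matching form on $\T^n$ which vanishes at one point vanishes identically, and the claim follows.

\emph{Closed coframes}: Let $s$ be the rank of $Q$. By a \emph{coframe} we mean an $s$-tuple $\beta$ of leafwise $1$-forms with $Q=\sum_i\beta_i^2$. Its members are pointwise independent sections of $\cA$, and two coframes differ by an orthogonal matrix function. Cover $\T^n$ by the domains of finitely many coframes $\omega$ of class $\cC(W)$. Since $\cA$ is locally spanned by the closed forms $d_Wu$, each $d_W\omega_i$ is a bounded section of $T^*W\wedge\cA$.

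Let $B$ be a ball of small fixed radius in a leaf. For each of the $(\deg S)^k$ inverse branches $\phi$ of $S^k$ on $B$, choose one of our coframes $\omega$ which is defined on $\phi(B)$, and put $\beta^\phi:=c^{k/2}\phi^*\omega$. This is a coframe on $B$, because $S^*Q=cQ$. Pulling back one step at a time expresses $\beta^\phi$ as a product as in \eqref{eq:products}, applied to one of our coframes on $B$. So the derivatives of $\beta^\phi$ of each order are bounded, uniformly in $B$, $k$ and $\phi$. Moreover, for $x\in B$ we have $|d_W\beta^\phi(x)|\ll c^{k/2}\theta^k\|A^k_{\phi x}\|$. Hence
\[
\frac1{(\deg S)^k}\sum_\phi|d_W\beta^\phi(x)|^2\ll\theta^{2k}\rho^{-k}\|\cL^k\|\longrightarrow0 ,
\]
uniformly on $B$. For each $k$ choose a branch which minimises $\int_B|d_W\beta^\phi|^2$. A limit along a subsequence is a closed coframe $\beta$ on $B$, with the same bounds on its derivatives.

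If $\beta$ and $O\beta$ are both closed, then the skew matrix of $1$-forms $\Omega:=O^{-1}d_WO$ satisfies $\sum_j\Omega_{ij}\wedge\beta_j=0$. By Cartan's lemma, $\Omega_{ij}=\sum_kc_{ijk}\beta_k$ with $c_{ijk}$ symmetric in $j,k$. Being also skew in $i,j$, these coefficients vanish. So closed coframes are unique up to a constant orthogonal matrix. As the leaves of $W$ in $\R^n$ are simply connected, on each of them there is a global closed coframe $d_WU$, where $U$ takes values in $\R^s$ and is unique up to an isometry of $\R^s$.

\emph{The contradiction}: Put $\Delta(x,x'):=|U(x)-U(x')|^2$. By uniqueness, $\Delta$ is $\Z^n$-invariant and satisfies $\Delta(Sx,Sx')=c\Delta(x,x')$. By the uniform bounds, closed coframes on a convergent sequence of leaves have a subsequence converging to a closed coframe on the limit leaf. So uniqueness also shows that $\Delta$ is continuous. Let $q\neq0$ be the quadratic form on $W$ given by Lemma \ref{lem:screw}, and let $\cZ$ be the space of functionals on $\R^n$ which vanish on the kernel of $q$. This space is invariant under $\ell\mapsto\ell L$, and it contains a functional which does not vanish on $W$.

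Let $\ell\in\cZ$. On each leaf, $\ell H_S$ is an affine function of $U$, whose linear part has norm independent of the leaf. Hence $\ell H_S$ is of class $\cC(W)$, and its leafwise differential lies in $\cA$. With $(u,v)$ as in Lemma \ref{lem:matching}, we can therefore write locally $\ell H_S=\psi(b,u)$, where $\psi$ is smooth in $u$ with locally bounded derivatives. Then $\ell H_T=\psi(b,v)$, and so the H\"older function $\ell H_T$ is of class $\cC(W)$ as well. In particular, $\ell H_S$ is of class $\cC(W_S)$ and $\ell H_T$ is of class $\cC(W_T)$. By Proposition \ref{prop:leafwise}, each $\ell\in\cZ$ vanishes on $W_S$ and on $W_T$, and hence on $W$. This contradiction completes the proof of Theorem \ref{thm:main}.

\medskip
{\em Proof of Corollary \ref{cor:dichotomy}}: If (1) fails, then $\cD=\emptyset$ by Theorem \ref{thm:general} or Theorem \ref{thm:main}. For each $\epsilon>0$, all sufficiently small balls of radius $t$ about a point of $\cD_0$ have images of volume at most $\epsilon t^n$. By the $5r$-covering lemma, $\Theta(\cD_0)$ is a null set. Hence $\Theta(\cD_\sim)$ has full volume, and $n\leq\alpha^{-1}\dim_H(\cD_\sim)$. Finally, if $\Theta$ is Lipschitz, then $\cD_\sim$ is a null set by Rademacher's theorem, and so is its image. This excludes (2). \qed

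\section{Examples}\label{sec:examples}

\textbf{Example 1} (\emph{A non-zero derivative is not enough}):
Let $S=L=\left(\begin{smallmatrix}3&1\\1&2\end{smallmatrix}\right)$. This matrix is irreducible, with eigenvalues $1<\lambda_1<\lambda_2$. Let $e_1,e_2$ be corresponding eigenvectors, and let $x_1,x_2$ be the associated coordinates. Put $T:=L+\phi\,e_2$, where $\phi$ is a small smooth function on $\T^2$ with $\phi(x)=\epsilon x_2$ near $0$, for some $\epsilon>0$. The conjugacy close to the identity fixes $0$ and has the form $\Theta(x)=(x_1,\eta(x))$. So both maps preserve the linear foliation in the direction $e_2$, and $\Theta$ is smooth across it. As long as $x,Lx,\dots,L^kx$ stay near $0$, we have $\eta(x)=(\lambda_2+\epsilon)^{-k}\eta(L^kx)$. Hence $|\eta(x)|\ll|x|^a$, where $a=\log(\lambda_2+\epsilon)/\log\lambda_2>1$. Thus $D_0\Theta$ exists and has rank one. By Theorem \ref{thm:main}, the derivative of $\Theta$ is invertible at no point.

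\medskip
\textbf{Example 2} (\emph{A bi-Lipschitz conjugacy which is not $C^1$}):
Let $R(x):=2x+\frac1{2\pi}\sin(2\pi x)$ modulo $1$. This is the endpoint of the sine family of \cite{JKPS}. We have $1\leq R'\leq3$ and $(R^2)'>1$, so $R$ is expanding for a suitable metric. With $\phi(x):=(1-\cos2\pi x)^2$, consider the analytic expanding maps of $\T^2$ given by
\[
S(x,y):=(R(x),3y),\qquad T(x,y):=(R(x),3y-\phi(x)).
\]
They are conjugate by $\Theta(x,y)=(x,y+\psi(x))$, where $\psi=\sum_{k\geq0}3^{-k-1}\phi\circ R^k$. Put $g_k:=3^{-k}(R^k)'$. Since $|\phi'|\leq4\pi(3-R')$, the derivative of the $k$-th term of this series is bounded in modulus by $4\pi(g_k-g_{k+1})$. These bounds telescope, and so $\psi$ is $4\pi$-Lipschitz. Hence $\Theta$ is bi-Lipschitz, and $\cD$ has full measure.

On the other hand, let $x_k$ be the $k$-th preimage of $1/2$ under the inverse branch of $R$ which fixes $0$. Then $0<x_k\ll3^{-k}$ and $\psi(x_k)\geq4\cdot3^{-k-1}$. As $\psi$ is even and $\psi(0)=0$, it is not differentiable at $0$. So for reducible linear parts even a bi-Lipschitz conjugacy need not be differentiable everywhere.

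\section{Proofs of Propositions \ref{prop:generic} and \ref{prop:sharp}}\label{sec:props}

{\em Proof of Proposition \ref{prop:generic}}: Every expanding map has a fixed point $p$. Suppose that the eigenvalues $\lambda_i$ of $A:=D_pS$ are distinct, and that $\lambda_i\neq\lambda^a$ for all multi-indices $a$ with $|a|\geq2$. As $A$ is expanding, these are locally finitely many conditions, so they hold on an open and dense set of maps. By \cite{Sternberg} there is then a smooth surjective local diffeomorphism $\Psi:T_pM\to M$ with
\[
\Psi(0)=p,\qquad D_0\Psi=\id,\qquad\Psi\circ A=S\circ\Psi.
\]
It is the limit of $S^k\circ\Psi_K\circ A^{-k}$, where $\Psi_K$ is its Taylor polynomial of high order, and it depends continuously on $S$ in the local $C^1$ topology.

Let $E$ be a smooth invariant subbundle, and put $V:=E_p$. Near $0$, the pull-back of $E$ by $\Psi$ is the graph of a linear map from $V$ to its $A$-invariant complement. In an eigenbasis, the entries of this map satisfy $\phi_{ij}\circ A=\lambda_i\lambda_j^{-1}\phi_{ij}$ and $\phi_{ij}(0)=0$. By non-resonance they are flat, and hence zero. By invariance, the pull-back of $E$ is everywhere equal to $V$. Consequently, $D_q\Psi$ preserves $V$ whenever $\Psi(q)=p$.

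There are only finitely many $A$-invariant subspaces. So it is an open condition that for some $q$ with $\Psi(q)=p$ the map $D_q\Psi$ preserves none of them, apart from $0$ and $T_pM$. It remains to show that this condition is dense. Take $z\neq p$ with $S(z)=p$, and choose $q$ with $\Psi(A^{-1}q)=z$. The points $\Psi(A^{-j}q)$, $j\geq2$, converge to $p$, and they differ from $z$ since $z$ is not periodic. Perturb $S$ in a small neighbourhood of $z$, keeping $S(z)=p$ and replacing $D_zS$ by $(\id+X)D_zS$. This leaves $\Psi$ unchanged near $0$ and near $A^{-1}q$, and it replaces $D_q\Psi$ by $(\id+X)D_q\Psi$. For a generic small $X$ the condition is satisfied. \qed

\medskip
{\em Proof of Proposition \ref{prop:sharp}}: The matrix $L$ has a proper non-zero rational invariant subspace. In a suitable basis of $\Z^n$ we therefore have $L(x,y)=(L_1x,L_3x+L_2y)$ on $\T^{n_1}\times\T^{n_2}$, with $n_1,n_2\geq1$. Choose $\nu>1$ such that all eigenvalues of $L_2$ have modulus greater than $\nu^2$.

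We first weaken the fixed point of $L_1$. In a Euclidean norm which $L_1$ expands, write $L_1=OP$ with $O$ orthogonal and $P>\id$ symmetric. Put $P_t:=(1-t)P+t\nu\id$. Let $t:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on some interval $[0,\epsilon]$, equal to $0$ outside a small neighbourhood of $0$, and such that $\sup_s|s\,t'(s)|$ is small. Put $S_1(x):=OP_{t(|x|)}x$ near $0$, and $S_1:=L_1$ elsewhere. Then $S_1$ is expanding and homotopic to $L_1$, and $|S_1x|=\nu|x|$ for $|x|\leq\epsilon$. The map
\[
S(x,y):=(S_1x,L_3x+L_2y)
\]
has a block triangular derivative with expanding diagonal blocks, so it is expanding as well.

Choose a periodic point $p$ of $S$ outside $\{|x|\leq\epsilon\}$. Let $T:=S+(0,\phi)$, where $\phi$ is smooth, small, and supported in a neighbourhood of $p$ which meets neither this set nor the rest of the orbit of $p$. We arrange that $\phi(p)=0$, and that the Jacobians of $S$ and $T$ at $p$ have different moduli. The conjugacy close to the identity is $\Theta=\id+(0,\psi)$, where $\psi$ is the unique continuous solution of the contracting equation $\psi=L_2^{-1}(\psi\circ S-\phi\circ(\id+(0,\psi)))$. Thus
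\[
\psi=-\sum_{k\geq0}L_2^{-k-1}\,\phi\circ\Theta\circ S^k.
\]
At a point $(x,y)$, all terms with $\nu^k|x|\leq\epsilon$ vanish. Hence $|\psi(x,y)|\ll|x|^2$, and $\Theta$ is differentiable, with derivative the identity, at each point of $\{0\}\times\T^{n_2}$.

Suppose that $\Theta$ were $C^1$. Then its rank would be constant by \eqref{eq:rank}, and so $\Theta$ would be a $C^1$ diffeomorphism. By uniqueness, $\psi$ vanishes on the orbit of $p$, so $\Theta(p)=p$. The return maps of $S$ and $T$ at $p$ would then have the same Jacobian, contrary to the choice of $\phi$. \qed

\end{document}
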